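\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\Levi}{\mathcal L}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\dist}{\operatorname{dist}}

\title[Bounded realizations of Teichm\"uller space]{Bounded realizations of Teichm\"uller space are nowhere convex and nowhere $C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $D\subset\C^n$, $n\ge2$, be a bounded domain biholomorphic to a Teichm\"uller space. We prove that $D$ is not locally convex at any boundary point, in any local holomorphic coordinates. This proves a conjecture of Gupta and Seshadri in every dimension, with no regularity assumption. We also prove, with no convexity assumption, that no nonempty open piece of $\partial D$ is a $C^2$ hypersurface or a Levi-flat Lipschitz hypersurface.
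\end{abstract}

\maketitle

\section{Introduction}

Let $\T=\T_{g,m}$ be the Teichm\"uller space of surfaces of genus $g$ with $m$ punctures, and assume $n=3g-3+m\ge2$. A \emph{bounded realization} is a bounded domain $D\subset\C^n$ biholomorphic to $\T$.

Kim \cite{Kim} showed that the Bers realization is not convex. Markovic \cite{Mar} and Gekhtman--Markovic \cite{GM} showed that no bounded realization is convex. Gupta and Seshadri \cite[Conjecture 2]{GS} conjectured, for closed surfaces, that no bounded realization is locally convex at even one boundary point.

\subsection*{Previous results}
Gupta and Seshadri \cite{GS} excluded locally strictly convex points, and Liu and Wang \cite{LW} excluded locally log-type convex points. Pu and Wang \cite{PW1} excluded locally convexifiable points that are local holomorphic peak points. The best previous results on the conjecture are due to Liu, Pu and Wang \cite{LPW}. They proved it for $n=2$. For general $n$ they excluded locally convex patches that either are $C^2$ or contain a complex hypersurface through each point.

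Without convexity, it was known that $\partial D$ cannot be $C^2$ everywhere (Yau; see \cite[Theorem 1.2]{GS}) or piecewise $C^2$ everywhere \cite{PW1}. The proofs in \cite{GS,PW1} use the global hypothesis to find a strongly convex point or a ``good corner''. A single smooth patch need not contain such a point.

\subsection*{New results}

\begin{theorem}\label{main}
Let $D\subset\C^n$, $n\ge2$, be a bounded realization of $\T_{g,m}$, and let $U\subset\C^n$ be an open set meeting $\partial D$.
\begin{enumerate}
\item[(a)] There is no injective holomorphic map $\Phi:U\to\C^n$ such that $\Phi(D\cap U)$ is convex. In particular, $D$ has no locally convex boundary point.
\item[(b)] $\partial D\cap U$ is not a $C^2$ real hypersurface.
\item[(c)] $\partial D\cap U$ is not a Lipschitz hypersurface containing a germ of a complex $(n-1)$-manifold through each of its points.
\end{enumerate}
\end{theorem}

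Here a Lipschitz hypersurface is locally the graph of a Lipschitz function. Part (a) proves the Gupta--Seshadri conjecture, also for punctured surfaces, and answers the problem posed in \cite{LPW}. Parts (b) and (c) remove convexity from the two main theorems of \cite{LPW}. By (b), no bounded realization is semialgebraic, because the boundary of a bounded semialgebraic domain is a smooth hypersurface near some point.

\subsection*{Method}
The difficulty lies in patches covered by analytic discs. The failure of global convexity does not rule these out. For example, $\Delta\times D$, where $\Delta$ is the unit disc, has locally convex boundary points.

Our main tool, Proposition \ref{key}, says that $\partial D$ contains no nondegenerate Lipschitz family of analytic discs, even one parametrized only by a set of positive measure. It replaces the holomorphic families of attached discs used in \cite{LPW}. Its proof is a blow-up argument in which the base point of the Bers embedding moves to the boundary.

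We then construct such Lipschitz families. In the convex case, an integral formula over the normal bundle produces a set of positive measure on which the directions of the boundary discs are Lipschitz.

\section{Preliminaries}

We identify $\T$ with $D$. Write $\Delta_r=\{s\in\C:|s|<r\}$ and $\ell\cdot z=\sum_j\ell_jz_j$. Polynomials are always holomorphic. We use the following known facts; see \cite{GL} for the classical theory.

\begin{enumerate}
\item[(T1)] $D$ is pseudoconvex, and the Teichm\"uller distance $d_\T$ is its Kobayashi distance. Since $D$ is bounded, $|x-y|\le C\,d_\T(x,y)$.
\item[(T2)] The mapping class group $\Mod$ acts properly discontinuously by biholomorphisms. The quotient is an irreducible quasi-projective variety \cite{Kn}.
\item[(T3)] The Carath\'eodory distance of $\T$ is not equal to $d_\T$ \cite{Mar,GM}; see also \cite{LM}.
\item[(T4)] For each $x\in\T$, the Bers embedding $\beta_x$ maps $\T$ biholomorphically onto a domain in an $n$-dimensional normed space, with $\beta_x(x)=0$. After scaling the norm, the image lies in the unit ball and contains the ball of radius $1/3$ (Nehari, Ahlfors--Weill). Hence
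\[
\|\beta_x(y)\|\ge\tfrac13\tanh d_\T(x,y).
\]
\end{enumerate}

The next lemma is also classical; compare \cite{Be81}. It underlies the rigidity theorem for holomorphic discs in \cite{Tan}.

\begin{lemma}\label{bers}
Let $\beta$ be a Bers embedding and $X=\overline{\beta(\T)}$. There is a countable family of continuous functions $\lambda_\gamma:X\to\Delta\cup\{1\}$, each mapping $\beta(\T)$ holomorphically into $\Delta$, with the following property. Suppose that $\beta(x_j)\to q\in X\setminus\beta(\T)$ and that $\lambda_\gamma(q)\ne1$ for all $\gamma$. If $d_\T(x_j,x_j')$ is bounded, then $\beta(x_j')\to q$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the base Fuchsian group. Each $q\in X$ is the Schwarzian derivative of a normalized univalent function $W_q$ on a half-plane. It induces a faithful representation $\theta_q$ of $\Gamma$ onto a Kleinian group, and both $W_q$ and $\theta_q$ depend holomorphically on $q$ \cite{Be70}.

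For hyperbolic $\gamma\in\Gamma$, let $\lambda_\gamma(q)$ be the root of
\[
\lambda+\lambda^{-1}+2=\operatorname{tr}^2\theta_q(\gamma)
\]
with $|\lambda|\le1$. The element $\theta_q(\gamma)$ is loxodromic or parabolic, and it is loxodromic when $q\in\beta(\T)$. So $\lambda_\gamma$ has the stated regularity and range.

Now let $q$ be as in the statement. Then $\theta_q$ has no accidental parabolics. By Bers and Maskit \cite{Be70,Mas}, the group $\theta_q(\Gamma)$ is totally degenerate: its domain of discontinuity is the image of $W_q$.

Pass to a subsequence with $\beta(x_j')\to q'$. There are uniformly quasiconformal maps $F_j$ of the sphere that conjugate $\theta_{\beta(x_j)}$ to $\theta_{\beta(x_j')}$ and satisfy $F_j\circ W_{\beta(x_j)}=W_{\beta(x_j')}$. A subsequence converges to a quasiconformal conjugacy $F$ from $\theta_q$ to $\theta_{q'}$ with $F\circ W_q=W_{q'}$. The Beltrami coefficient of $F$ is invariant and supported on the limit set of a finitely generated Kleinian group. By Sullivan's theorem \cite{Su} it vanishes. Thus $F$ is M\"obius, and $q'=q$.
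\end{proof}

A \emph{boundary chart} is a triple $(U,\iota,\Omega)$ of open sets $\Omega\subset U\subset\C^k$ and an injective holomorphic map $\iota:U\to\C^n$ such that
\[
\iota(\Omega)\subset D,\qquad M:=\partial\Omega\cap U\ne\varnothing,\qquad \iota(M)\subset\partial D.
\]
If $k=n$, then $\iota(\Omega)$ is open and closed in $D\cap\iota(U)$. We may shrink $U$, change coordinates, or restrict to a complex affine subspace, as long as $M$ stays nonempty.

If $\partial D$ is a Lipschitz hypersurface near a point, then at least one of its two local sides lies in $D$. This side gives a boundary chart.

\section{Lipschitz families of boundary discs}

The derivative of a Lipschitz map on a compact set $G\subset\R^N$ means the derivative of a Lipschitz extension. It is well defined almost everywhere on $G$.

\begin{proposition}\label{key}
Let $(U,\iota,\Omega)$ be a boundary chart with $U\subset\C^N\times\C$, $N\ge1$. There do not exist a compact set $G\subset\R^N$ of positive measure, numbers $r,c,t_0>0$, a vector $\nu\in\C^N$ and a map $Z:G\times\Delta_r\to\C^N$ such that:
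\begin{enumerate}
\item[(i)] $Z(\xi,s)$ is holomorphic in $s$, and Lipschitz in $\xi$ uniformly in $s$;
\item[(ii)] the complex $N\times N$ matrix $D_\xi Z(\xi,0)$ is invertible for almost every $\xi\in G$;
\item[(iii)] for all $\xi$ and $s$ we have $(Z(\xi,s),s)\in M$, and
\[
(Z(\xi,s)+t\nu+u,\,s)\in\Omega\qquad(0<t<t_0,\ u\in\C^N,\ |u|<ct).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that these data exist.

\medskip\noindent\emph{Step 1: two slices.}
Choose $L$ so that every $Z(\cdot,s)$ has an $L$-Lipschitz extension to $\R^N$. After shrinking $G$, we may assume that $D_\xi Z(\xi,0)^{-1}$ is bounded on $G$. We may also assume that $G$ lies in the interior of a closed ball $B$ with $(L/c)\operatorname{diam}B<t_0/2$.

By the Schwarz lemma, $Z(\cdot,s)-Z(\cdot,0)$ has Lipschitz constant $O(|s|)$ on $G$. Put $s_0=0$. Fix $s_1\ne0$ so small that, for almost every $\xi\in G$, the matrices $A_i(\xi)=D_\xi Z(\xi,s_i)$, $i=0,1$, are invertible and
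\[
|A_1(\xi)A_0(\xi)^{-1}\nu-\nu|<c/2 .
\]
Let $\widetilde Z_i$ be an $L$-Lipschitz extension of $Z(\cdot,s_i)$, and set
\[
Z_i=\widetilde Z_i+\frac Lc\dist(\cdot,G)\,\nu,\qquad J_i=\det DZ_i .
\]
Applying (iii) at a point of $G$ nearest to $\xi$ gives
\begin{equation}\label{cone}
(Z_i(\xi)+t\nu+u,\,s_i)\in\Omega\qquad(\xi\in B,\ 0<t<t_0/2,\ |u|<ct).
\end{equation}

Fix a density point $\xi_0$ of $G$ at which $Z_0$ and $Z_1$ are differentiable, which is a Lebesgue point of $J_0$ and $J_1$, and at which the matrices $A_i=DZ_i(\xi_0)$ have the properties above. Put
\[
b=A_0^{-1}\nu,\qquad \nu_i=A_ib,\qquad p_i(\xi,t)=\iota(Z_i(\xi)+t\nu_i,\,s_i).
\]
Then $\nu_0=\nu$ and $|\nu_1-\nu|<c/2$. So $p_i(\xi,t)\in D$ for $\xi\in B$ and $0<t<t_0/2$.

There is a constant $R$ such that
\begin{equation}\label{bounded}
d_\T(p_0(\xi,t),p_1(\xi,t))\le R\qquad(\xi\in G).
\end{equation}
Indeed, the two points are joined by the images under $\iota$ of the following two discs in $\Omega$:
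\[
s\mapsto(Z(\xi,s)+t\nu,s),\quad |s|<r;\qquad
\zeta\mapsto(Z_1(\xi)+t\nu+t\zeta(\nu_1-\nu),s_1),\quad |\zeta|<2.
\]

\medskip\noindent\emph{Step 2: a uniform estimate.}
Let $h$ be holomorphic on $D$ with $|h|\le1$, and let $\chi\in C^1_c(\operatorname{int}B)$. We claim that
\begin{equation}\label{stokes}
\left|\frac{d}{dt}\int h(p_i(\xi,t))\,\chi(\xi)J_i(\xi)\,d\xi\right|\le C\|\nabla\chi\|_{L^1},
\end{equation}
with $C$ independent of $h$, $\chi$ and $t$.

Write $\tilde h(z)=h(\iota(z,s_i))$ and $dz=dz_1\wedge\dots\wedge dz_N$. Let $\omega$ be the contraction of $dz$ with $\nu_i$. Since $\tilde h$ is holomorphic, $d(\tilde h\omega)=(\partial_{\nu_i}\tilde h)\,dz$. Pullback by the Lipschitz map $F=Z_i+t\nu_i$ commutes with $d$ in the sense of distributions, as one sees by mollifying $F$. The derivative in \eqref{stokes} therefore equals
\[
\int\chi\,F^*d(\tilde h\omega)=-\int d\chi\wedge F^*(\tilde h\omega).
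\]
The form $F^*(\tilde h\omega)$ is uniformly bounded, which proves the claim.

\medskip\noindent\emph{Step 3: the two slices have the same Bers boundary values.}
We show that every Bers embedding $\beta$ satisfies
\begin{equation}\label{same}
\lim_{t\to0}\int_G\|\beta(p_0(\xi,t))-\beta(p_1(\xi,t))\|\,d\xi=0 .
\end{equation}
Use the notation of Lemma \ref{bers}, and put $X_\gamma=\{\lambda_\gamma=1\}$. Let $t_j\to0$. Let $\sigma_j$ be the image of Lebesgue measure on $B$ under
\[
\xi\mapsto(\xi,\beta(p_0(\xi,t_j)))\in B\times X .
\]
After passing to a subsequence, $\sigma_j$ converges weakly to a measure $\sigma$. All these measures have Lebesgue measure as their first marginal. Hence the integrals of $f(\xi)\psi(q)$ converge for all $f\in L^1(B)$ and $\psi\in C(X)$.

For $\xi\in G$, the point $p_0(\xi,t_j)$ tends to $\partial D$. Thus $\sigma(G\times\beta(\T))=0$.

Next apply \eqref{stokes} to $h=(\lambda_\gamma\circ\beta)^k$, integrate from $t_j$ to $t$, and let $j\to\infty$. This gives
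\[
\left|\int\chi J_0\,\lambda_\gamma^k\,d\sigma\right|
\le\int|\chi J_0|\,|\lambda_\gamma(\beta(p_0(\xi,t)))|^k\,d\xi+Ct\|\nabla\chi\|_{L^1}.
\]
Let $k\to\infty$ and then $t\to0$. We obtain $\int_{B\times X_\gamma}\chi J_0\,d\sigma=0$ for every $\chi$. The first marginal of $\sigma|_{B\times X_\gamma}$ is absolutely continuous, and $J_0\ne0$ almost everywhere on $G$. Therefore $\sigma(G\times X_\gamma)=0$.

Given $\varepsilon>0$, let $Y$ be the closure of
\[
\{\beta(x):\ \|\beta(x)-\beta(x')\|\ge\varepsilon\text{ for some $x'$ with }d_\T(x,x')\le R\}.
\]
By Lemma \ref{bers}, $Y\subset\beta(\T)\cup\bigcup_\gamma X_\gamma$. So the compact set $G\times Y$ is $\sigma$-null, and hence $\sigma_j(G\times Y)\to0$. By \eqref{bounded}, the integrand in \eqref{same} tends to zero in measure along the subsequence. The integrand is bounded and the sequence $(t_j)$ was arbitrary, so \eqref{same} follows.

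\medskip\noindent\emph{Step 4: blow-up with a moving base point.}
Let $\delta_j\downarrow0$, and put $x_j=p_0(\xi_0,\delta_j)$ and $x_j'=p_1(\xi_0,\delta_j)$. These sequences have different limits in $\C^n$, because $s_1\ne s_0$ and $\iota$ is injective. By (T1) and (T4), there are $\kappa>0$ and functions $h_j$, each a linear functional of norm one composed with $\beta_{x_j}$, such that
\begin{equation}\label{separate}
|h_j|\le1,\qquad |h_j(x_j)-h_j(x_j')|\ge\kappa .
\end{equation}
Define
\[
H_{ij}(\zeta)=h_j\bigl(\iota(Z_i(\xi_0)+\delta_jA_i\zeta,\,s_i)\bigr)
\]
and consider the open set
\[
W=\{\xi+tb+u:\ \xi\in\R^N,\ t>0,\ |A_0u|<ct/2,\ |A_1u|<ct/2\}\subset\C^N .
\]
We have $Z_i(\xi_0+\delta_j\xi)=Z_i(\xi_0)+\delta_jA_i\xi+o(\delta_j)$, locally uniformly in $\xi$. So \eqref{cone} shows that $H_{ij}$ is defined on any given compact subset of $W$ for large $j$. After passing to a subsequence, $H_{ij}\to H_i$ locally uniformly on $W$. Put $H=H_0-H_1$. By \eqref{separate},
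\begin{equation}\label{nonzero}
|H(b)|\ge\kappa .
\end{equation}

For $\chi\in C^1_c(\R^N)$, let
\[
I_{ij}(t)=\int h_j\bigl(p_i(\xi_0+\delta_j\xi,\delta_jt)\bigr)\,\chi(\xi)\,\frac{J_i(\xi_0+\delta_j\xi)}{J_i(\xi_0)}\,d\xi .
\]
The quotient of Jacobians tends to $1$ in $L^1_{\rm loc}$. Hence, for each $t>0$,
\[
\lim_{j\to\infty}I_{ij}(t)=\int H_i(\xi+tb)\chi(\xi)\,d\xi .
\]
Rescaling \eqref{stokes} gives $|I_{ij}'(t)|\le C\|\nabla\chi\|_{L^1}$, uniformly in $j$. For fixed $j$, apply \eqref{same} to $\beta_{x_j}$. It shows that $\limsup_{t\to0}|I_{0j}(t)-I_{1j}(t)|$ is at most
\[
\varepsilon_j:=\sum_{i=0}^1\int|\chi(\xi)|\left|\frac{J_i(\xi_0+\delta_j\xi)}{J_i(\xi_0)}-1\right|d\xi
+2\int_{\{\xi_0+\delta_j\xi\notin G\}}|\chi|\,d\xi .
\]
By the choice of $\xi_0$, we have $\varepsilon_j\to0$. The two bounds together give
\[
|I_{0j}(t)-I_{1j}(t)|\le\varepsilon_j+2Ct\|\nabla\chi\|_{L^1}.
\]
In the limit,
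\[
\left|\int H(\xi+tb)\chi(\xi)\,d\xi\right|\le2Ct\|\nabla\chi\|_{L^1}.
\]
The same bound holds for all translates of $\chi$. Consequently the function
\[
w\longmapsto\int H(\xi+w\Ima b)\chi(\xi)\,d\xi,
\]
which is holomorphic for $\Ima w>0$, is $O(\Ima w)$. By the reflection principle it vanishes identically. As $\chi$ is arbitrary, $H=0$ on $\R^N+i\Ima b$. This set contains $b$, contradicting \eqref{nonzero}.
\end{proof}

\section{Convex patches}

\subsection{Complex extreme points}
Let $K\subset\C^N$ be compact and convex, and let $p\in K$. Put
\[
T_p=\{u:\ p\pm\varepsilon u\in K\text{ for some }\varepsilon>0\},\qquad T_p^c=T_p\cap iT_p .
\]
Then $T_p$ is a real subspace, and $K$ contains a neighborhood of $p$ in $p+T_p$. The point $p$ is \emph{complex extreme} if $T_p^c=0$.

\begin{lemma}\label{extreme}
Let $p$ be complex extreme. Then the point mass at $p$ is the only probability measure $\mu$ on $K$ with $\int h\,d\mu=h(p)$ for all polynomials $h$. Consequently, $p$ is not in the polynomial hull of any compact subset of $K\setminus\{p\}$.
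\end{lemma}

\begin{proof}
The barycenter of $\mu$ is $p$. Suppose $\mu(E)>0$, and let $x_E$ be the barycenter of $\mu|_E$. Either $x_E=p$, or $p$ lies in an open segment from $x_E$ to a point of $K$. In both cases $x_E\in p+T_p$. Taking small balls for $E$, we see that $\mu$ is supported in $p+T_p$.

Since $T_p$ is totally real, $|z-p|^2$ agrees on $p+T_p$ with a polynomial. Hence $\int|z-p|^2d\mu=0$. For the last assertion, recall that every point in the polynomial hull of a compact set has a representing probability measure on that set.
\end{proof}

The next proposition is essentially \cite[Theorem 1.15]{PW1}. We prove it in the form needed here. The Liouville argument for orbit accumulation appears in \cite{PW2}, and the use of limits along an orbit goes back to Frankel \cite{Fra}.

\begin{proposition}\label{peak}
Let $(U,\iota,\Omega)$ be a boundary chart with $U\subset\C^n$ and $\Omega$ bounded and convex. Then no point of $M$ is complex extreme in $\overline\Omega$.
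\end{proposition}

\begin{proof}
Suppose $p\in M$ is complex extreme, and let $V\Subset U$ be a small ball about $p$. By Lemma \ref{extreme}, there is a polynomial $h$ with
\[
|h(p)|>1>\max_{\overline\Omega\setminus V}|h| .
\]
Define $u=\max(|h\circ\iota^{-1}|,1)$ on $\iota(\Omega)$, and $u=1$ on the rest of $D$. Then $u$ is bounded and plurisubharmonic, and $\{u>1\}$ is a nonempty open subset of $\iota(\Omega\cap V)$.

The function $\hat u=\sup_{\varphi\in\Mod}u\circ\varphi$ agrees almost everywhere with its upper semicontinuous regularization, which is bounded, plurisubharmonic and invariant. The regularization descends to a smooth Zariski-open subset of moduli space. By (T2) it extends to a smooth projective compactification, so it is constant. Thus $\hat u>1$ almost everywhere. In other words, almost every orbit meets $\iota(\Omega\cap V)$.

Let $V$ shrink to $p$ along a sequence. We obtain $x_0\in D$ and $\varphi_j\in\Mod$ with $\varphi_j(x_0)\in\iota(\Omega)$ and $\varphi_j(x_0)\to\iota(p)$. By Montel's theorem we may assume that $\varphi_j\to\varphi_\infty$ locally uniformly on $D$.

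Let $B$ be a small ball centered at $x_0$. For large $j$, the connected set $\varphi_j(B)$ lies in $D\cap\iota(U)$, hence in $\iota(\Omega)$. So $\iota^{-1}\circ\varphi_\infty$ maps $B$ into $\overline\Omega$. Lemma \ref{extreme}, applied to the image of the normalized volume of $B$, shows that this map is constant. Hence $\varphi_\infty\equiv\iota(p)$ on $D$. By connectedness again, on any relatively compact subdomain of $D$ the map $f_j=\iota^{-1}\circ\varphi_j$ is eventually defined and takes values in $\Omega$.

Fix $x,y\in D$, and let $k_\Omega$ be the Kobayashi distance of $\Omega$. By Lempert's theorem \cite{Le}, there are holomorphic maps $\psi_j:\Omega\to\Delta$ with $\psi_j(f_j(x))=0$ and
\[
\tanh^{-1}|\psi_j(f_j(y))|=k_\Omega(f_j(x),f_j(y))\ge d_\T(\varphi_j(x),\varphi_j(y))=d_\T(x,y).
\]
A subsequence of $\psi_j\circ f_j$ converges to a holomorphic map $\psi:D\to\Delta$ with $\psi(x)=0$ and $\tanh^{-1}|\psi(y)|\ge d_\T(x,y)$. So the Carath\'eodory distance equals $d_\T$, contradicting (T3).
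\end{proof}

\subsection{The normal bundle near a complex extreme point}
Let $K\subset\C^N$ be compact and convex with nonempty interior. Let $P:\C^N\to K$ be the nearest-point projection, and put $\ell(y)=\overline{y-P(y)}$. Both maps are $1$-Lipschitz, and
\begin{equation}\label{support}
\Rea\,\ell(y)\cdot(z-P(y))\le0\qquad(z\in K).
\end{equation}
At points of differentiability, define the bounded function $\mathcal J$ by
\[
d\ell_1\wedge\dots\wedge d\ell_N\wedge dP_1\wedge\dots\wedge dP_N=\mathcal J(y)\,dy,
\]
where $dy$ is the volume form of $\C^N$.

\begin{lemma}\label{normal}
Let $p\in K$ be complex extreme, and let $V$ be an open neighborhood of $p$. Then the set $\{y\notin K:\ P(y)\in V,\ \mathcal J(y)\ne0\}$ has positive measure.
\end{lemma}

\begin{proof}
We first prove a formula of Cauchy--Fantappi\`e type. There is a constant $c_N\ne0$ such that, for every polynomial $h$ and every $z\in\operatorname{int}K$,
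\begin{equation}\label{CF}
c_Nh(z)=\int_{\C^N}h(P(y))\,e^{-\ell(y)\cdot(P(y)-z)}\mathcal J(y)\,dy .
\end{equation}
By translation assume $z=0$, and choose $r_0>0$ with $B(0,r_0)\subset K$. The form
\[
\Psi=h(x)e^{-\zeta\cdot x}\,d\zeta_1\wedge\dots\wedge d\zeta_N\wedge dx_1\wedge\dots\wedge dx_N
\]
on $\C^{2N}$ is closed. Write $Q=y-P(y)$. For $0\le\tau\le1$ consider the map
\[
\Gamma_\tau:\ y\longmapsto(x,\zeta)=\bigl(P+\tau Q,\ \overline{Q+\tau P}\bigr).
\]
By \eqref{support}, the real inner product satisfies $\langle Q,P\rangle\ge r_0|Q|$. Therefore, along $\Gamma_\tau$,
\[
\Rea\,\zeta\cdot x=(1+\tau^2)\langle Q,P\rangle+\tau(|P|^2+|Q|^2)\ge r_0|Q|\ge r_0|y|-C .
\]
So the pullback of $\Psi$ by this locally Lipschitz homotopy decays exponentially in $y$, uniformly in $\tau$. Stokes' theorem, applied with a cutoff in $y$, gives $\int\Gamma_0^*\Psi=\int\Gamma_1^*\Psi$. The first integral is the right side of \eqref{CF}. Since $\Gamma_1(y)=(y,\bar y)$, the second is a nonzero constant times
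\[
\int h(y)e^{-|y|^2}dy=\pi^Nh(0).
\]
This proves \eqref{CF}.

Note that $\mathcal J=0$ almost everywhere on $K$. If the set in the lemma were null, \eqref{CF} would give $|h(z)|\le C_z\sup_{K\setminus V}|h|$ for all polynomials $h$. Applying this to powers of $h$ shows that $z$ lies in the polynomial hull of $K\setminus V$. That hull is closed and would contain $\operatorname{int}K$, hence also $p$. This contradicts Lemma \ref{extreme}.
\end{proof}

\subsection{Proof of Theorem \ref{main}(a)}
Part (a) follows from the next statement, with $\iota=\Phi^{-1}$.

\begin{proposition}\label{convex}
There is no boundary chart $(U,\iota,\Omega)$ with $U\subset\C^n$ and $\Omega$ convex.
\end{proposition}

\begin{proof}
Suppose there is one. Shrinking $U$, we may assume that $\Omega$ is bounded. By Proposition \ref{peak}, the spaces $T_x^c$ of $\overline\Omega$ are nonzero for all $x\in M$.

\medskip\noindent\emph{Step 1: a transverse slice.}
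Let $k\ge1$ be the largest integer such that $\dim_\C T_x^c\ge k$ on some nonempty relatively open set $M_1\subset M$. As in \cite{LPW}, we use Baire's theorem to obtain discs of uniform size.

For $j\ge1$, consider the set of $x\in M_1$ for which some $k$-dimensional complex subspace $L_x$ satisfies
\[
x+\bigl(L_x\cap B(0,1/j)\bigr)\subset\overline\Omega .
\]
These sets cover $M_1$, and they are relatively closed because the Grassmannian is compact. So one of them contains a nonempty relatively open set $M_2$. By the maximality of $k$, some point of $M_2$ has $\dim_\C T^c_x=k$. Translate that point to $0$. Every limit of the spaces $L_x$ as $x\to0$ lies in $T_0^c$. Hence $L_x\to T_0^c$.

Choose $\nu\in\Omega$. Then $\nu\notin T_0^c$, since $0\notin\Omega$. Let $N=n-k$. Choose a complex complement $\C^N$ of $T_0^c$ that contains $\nu$, and choose a complex line $\C$ in $T_0^c$. Restrict the chart to $\C^N\times\C$, with coordinates $(z,s)$. The convex set
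\[
K=\{z\in\C^N:(z,0)\in\overline\Omega\}
\]
has $\nu$ as an interior point and $0$ as a complex extreme point.

For $x\in\partial K$ near $0$, the space $L_x$ is a graph over $T_0^c$. So it contains a vector $(v_x,1)\in\C^N\times\C$, and $v_x\to0$ as $x\to0$. Choose $c>0$ so that $\Omega$ contains the ball of radius $2c$ about $(\nu,0)$. There are then $r>0$ and an open neighborhood $V$ of $0$ in $\C^N$ such that
\begin{equation}\label{discs}
(x+sv_x,s)\in M\cap B(0,c)\qquad(x\in\partial K\cap V,\ |s|\le r).
\end{equation}
Here we use that an affine disc in $\overline\Omega$ centered on $\partial\Omega$ lies in $\partial\Omega$.

Use the maps $P$ and $\ell$ of $K$. On the open set $O=\{y\notin K:P(y)\in V\}$, put
\[
v(y)=v_{P(y)},\qquad Z(y,s)=P(y)+sv(y).
\]
Then $Z$ satisfies condition (iii) of Proposition \ref{key} with $t_0=1$. This follows from \eqref{discs}: if $q\in\overline\Omega$, $|q|<c$, $0<t<1$ and $|u|<ct$, then
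\[
q+t\nu+u=(1-t)q+t(\nu+q+u/t)\in\Omega .
\]

\medskip\noindent\emph{Step 2: a quadratic estimate.}
Let $y\in O$. The slice $\{s=0\}$ meets $\Omega$, so the Hahn--Banach theorem extends the supporting functional \eqref{support}. That is, there is $a(y)\in\C$ with
\[
\Rea\bigl[\ell(y)\cdot(z-P(y))+a(y)s\bigr]\le0\qquad((z,s)\in\overline\Omega).
\]
For $y,y'\in O$, put $\Lambda(y,y')=\ell(y)\cdot v(y')+a(y)$. Substitute $z=Z(y',s)$ in the last inequality and maximize over $|s|\le r$. Then use \eqref{support} at $y'$. We get
\begin{equation}\label{quadratic}
\begin{split}
r|\Lambda(y,y')|&\le\Rea\,\ell(y)\cdot(P(y)-P(y'))\\
&\le\Rea\,(\ell(y)-\ell(y'))\cdot(P(y)-P(y'))\le|y-y'|^2 .
\end{split}
\end{equation}

\medskip\noindent\emph{Step 3: Lipschitz regularity.}
Let $y\in O$ be a point of differentiability with $\mathcal J(y)\ne0$. The forms $d\ell_1,\dots,d\ell_N$ are linearly independent over $\C$ at $y$. So there are unit vectors $w_1,\dots,w_N$ such that the vectors $D\ell(y)w_i$ form a complex basis of $\C^N$.

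For $y'\ne y$ close to $y$, put $\delta=|y'-y|$ and $y_i=y+\delta w_i$. We have the identity
\[
(\ell(y_i)-\ell(y))\cdot(v(y')-v(y))=\Lambda(y_i,y')-\Lambda(y_i,y)-\Lambda(y,y')+\Lambda(y,y).
\]
By \eqref{quadratic}, the right side has modulus at most $6\delta^2/r$. The vectors $(\ell(y_i)-\ell(y))/\delta$ converge to a basis as $\delta\to0$. Therefore
\[
|v(y')-v(y)|\le C_y|y'-y|
\]
for all $y'$ near $y$. Thus $y$ belongs to one of the sets
\[
O_j=\{y\in O:\ |v(y')-v(y)|\le j|y'-y|\text{ for all }y'\in O\text{ with }|y'-y|<1/j\}.
\]
Each $O_j$ is relatively closed in $O$. Also, $\mathcal J(y)\ne0$ implies that some $N\times N$ minor of the complex $N\times2N$ matrix $DP(y)$ is nonzero.

By Lemma \ref{normal}, such points $y$ form a set of positive measure. So there are $j$, a choice of $N$ real coordinates, and a compact subset of $O_j$ of positive measure and diameter less than $1/j$, on which $P$ is differentiable and the corresponding minor is nonzero. By Fubini's theorem, some affine plane parallel to these $N$ coordinate axes meets this compact set in a set $G$ of positive $N$-dimensional measure.

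Identify the plane with $\R^N$. On $G\times\Delta_r$, the map $Z$ satisfies (i), (ii) and (iii). This contradicts Proposition \ref{key}.
\end{proof}

\section{$C^2$ patches: proof of Theorem \ref{main}(b)}

A smooth hypersurface of constant Levi rank has a smooth Levi foliation \cite{Fre}. In class $C^2$ the Levi kernel is a priori only continuous, so we construct the required Lipschitz family directly.

Suppose (b) fails. We get a boundary chart in which $U\subset\C^n$ is a ball and $\Omega=\{\rho<0\}$, where $\rho\in C^2$ and $d\rho\ne0$. By (T1), $\Omega$ is pseudoconvex.

\medskip\noindent\emph{Step 1: coordinates.}
Let $N-1$ be the largest rank of the Levi form on $M$, and assume that it is attained at $0$. If $N=n$, then $\Omega$ is strongly pseudoconvex at $0$. It is then convex in suitable local coordinates, contrary to Proposition \ref{convex}. So $N<n$.

Let $\C^N$ be spanned by the normal at $0$ and by an $(N-1)$-dimensional complex tangent subspace on which the Levi form is positive definite. Add one more complex direction, and restrict the chart to $\C^N\times\C$, with coordinates $(z,s)$.

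The slice $\{s=0\}$ is strongly pseudoconvex at $0$. Replace $\rho$ by $e^{A\rho}-1$ with $A$ large, and make the usual quadratic change of the variable $z$. Then $\rho_z=(\partial\rho/\partial z_j)_j$ is nonzero, and the real Hessian of $\rho$ in $z$ is positive definite, on a set $\{|z|\le a,\ |s|\le a\}\subset U$.

At each point of $M$ in this set, there is a complex tangent vector $w$ with
\begin{equation}\label{null}
\Levi\rho(w)=0,\qquad ds(w)\ne0,
\end{equation}
where $\Levi$ denotes the complex Hessian. Indeed, the complex tangent space has dimension $N$, and the Levi form has rank at most $N-1$. So there is a nonzero null vector. It has $ds(w)\neq0$ because $\Levi\rho$ is positive definite in the $z$ directions.

\medskip\noindent\emph{Step 2: discs attached to the conormal bundles of the slices.}
Put $\ell_0=\rho_z(0)$ and
\[
E_s=\{(z,\,t\rho_z(z,s)):\ \rho(z,s)=0,\ t>0\}\subset\C^{2N}.
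\]
Near $(0,\ell_0)$, this is a $C^1$ family of $C^1$ manifolds of real dimension $2N$. A tangent vector $(\dot z,\dot\ell)$ to $E_0$ at $(0,\ell_0)$ satisfies
\[
2\Rea\,\dot\ell\cdot\dot z=\operatorname{Hess}\rho(\dot z,\dot z)\ge0,
\]
with equality only if $\dot z=0$ and $\dot\ell\in\R\ell_0$. Multiplying the vector by $i$ changes the sign of the left side. Hence $E_0$ is totally real at this point.

We may therefore choose complex affine coordinates $\zeta$ on $\C^{2N}$, centered at $(0,\ell_0)$, in which locally
\[
E_s=\{\alpha+iR(\alpha,s):\ \alpha\in\R^{2N}\}.
\]
Here $R$ is $C^1$ and $\R^{2N}$-valued, with $R(0,0)=0$ and $D_\alpha R(0,0)=0$.

In these coordinates $z=\pi\zeta$ for a surjective complex linear map $\pi$. Choose a coordinate subspace $\R^N\subset\R^{2N}$ such that the corresponding $N\times N$ block of $\pi$ is invertible. Fix $0<\eta<1/2$ so small that this block stays invertible under all perturbations of norm at most $4\eta\|\pi\|$, as maps $\R^N\to\C^N$. Compose $R$, in the variable $\alpha$, with the nearest-point projection onto a small ball. This does not change $R$ near $0$. For small $s$, it makes $R$ globally $\eta$-Lipschitz in $\alpha$ and Lipschitz in $s$.

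We now solve Bishop's equation \cite{Bi} by the $L^2$ method used in \cite[Lemma 4.1]{LPW}. Give the circle $|s|=\varepsilon$ its normalized measure. Let $\mathcal H$ be the conjugation operator, which has norm one on $L^2$. For each $\xi\in\R^{2N}$, the contraction principle gives a unique solution $\alpha\in L^2$ of
\[
\alpha=\xi-\mathcal H\bigl[R(\alpha(s),s)\bigr].
\]
Write $\alpha^\theta(s)=\alpha(e^{i\theta}s)$. Since $\mathcal H$ commutes with rotations,
\[
\|\alpha^\theta-\alpha\|_2\le\eta\|\alpha^\theta-\alpha\|_2+C\varepsilon|\theta| .
\]
So the angular derivative of $\alpha$ is $O(\varepsilon)$ in $L^2$. The mean of $\alpha$ is $\xi$. Thus $\alpha$ is continuous and $\sup|\alpha-\xi|=O(\varepsilon)$.

The function $\zeta_\xi=\alpha+iR(\alpha,s)$ extends holomorphically to $\Delta_\varepsilon$, continuously up to the boundary, and $\sup|\zeta_\xi|=O(|\xi|+\varepsilon)$. For small $\xi$ and $\varepsilon$, we therefore have $\zeta_\xi(s)\in E_s$ when $|s|=\varepsilon$.

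The solution $\alpha\in L^2$ is $2$-Lipschitz in $\xi$. It follows that
\[
\|(\zeta_\xi-\xi)-(\zeta_{\xi'}-\xi')\|_2\le4\eta|\xi-\xi'| .
\]
Write $(Z(\xi,s),\ell(\xi,s))$ for $\zeta_\xi(s)$ in the original coordinates. Let $G$ be a small closed ball about $0$ in the chosen $\R^N$. By Cauchy's formula, $Z$ satisfies condition (i) of Proposition \ref{key} on $G\times\Delta_{\varepsilon/2}$. By the mean value property, $Z(\xi,0)-\pi\xi$ is $4\eta\|\pi\|$-Lipschitz. This gives (ii).

\medskip\noindent\emph{Step 3: the discs lie in $M$.}
Put $\nu=-\overline{\ell_0}$. Since $\rho$ is $C^1$, there are $c,t_0>0$ such that
\begin{equation}\label{smoothcone}
(z+t\nu+u,s)\in\Omega\qquad(0<t\le t_0,\ |u|<ct)
\end{equation}
for all $(z,s)\in M$ near $0$. Take $G$ and $\varepsilon$ small, fix $\xi\in G$, and omit $\xi$ from the notation.

For $0<t\le t_0$, the disc $s\mapsto(Z(s)+t\nu,s)$, $|s|\le\varepsilon$, has its boundary in $\Omega$. For $t=t_0$ the whole disc lies in $\Omega$, since it is close to the point $(t_0\nu,0)$. By pseudoconvexity and the continuity principle, all these discs lie in $\Omega$. Hence
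\[
\rho(Z(s),s)\le0\qquad(|s|\le\varepsilon).
\]

For the reverse inequality, consider
\[
Y=\{|z|\le a,\ |s|\le\varepsilon,\ \rho\le0\},\qquad f(z,s)=\Rea\,\ell(s)\cdot(z-Z(s)).
\]
On $Y\cap\{|s|=\varepsilon\}$ we have $f\le0$, because $(Z(s),\ell(s))\in E_s$ and $\rho(\cdot,s)$ is convex. Strong convexity gives $\rho(z,0)\ge2\Rea\,\ell_0\cdot z+c_0|z|^2$ for $|z|\le a$, with $c_0>0$. So $f<0$ on $Y\cap\{|z|=a\}$ once $G$ and $\varepsilon$ are small.

Suppose that $\rho(Z(s),s)<0$ for some $s\in\Delta_\varepsilon$. Since $\ell(s)\ne0$, the function $f$ then takes a positive value on $Y$. For small $\tau>0$, the function $\psi=f+\tau|s|^2$ therefore attains its maximum over $Y$ at a point with $|z|<a$ and $|s|<\varepsilon$. As $\psi_z\ne0$, this point lies on $M$.

At this point $d\psi=\lambda\,d\rho$ for some real $\lambda$, and the real Hessian of $\psi-\lambda\rho$ is negative semidefinite on $TM$. Apply this to $w$ and $iw$, with $w$ as in \eqref{null}. Since $f$ is pluriharmonic, we get
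\[
0<\tau|ds(w)|^2=\Levi\psi(w)\le\lambda\,\Levi\rho(w)=0,
\]
which is impossible.

Thus $(Z(\xi,s),s)\in M$ for all $\xi\in G$ and $|s|\le\varepsilon$. Together with \eqref{smoothcone}, this gives (iii). Proposition \ref{key} now yields a contradiction, and (b) is proved. \qed

\section{Levi-flat Lipschitz patches: proof of Theorem \ref{main}(c)}

Suppose (c) fails. After a translation and a unitary change of coordinates, we have a boundary chart near $0\in M$ of the form
\[
\Omega=\{(z,s')\in U:\ \Ima z>\phi(\Rea z,s')\},\qquad z\in\C,\ s'\in\C^{n-1},
\]
where $\phi$ is $L$-Lipschitz. A complex $(n-1)$-manifold in $M$ cannot be tangent to the $z$-axis. So it is locally the graph of a holomorphic function of $s'$.

Restrict $s'$ to a complex line with coordinate $s$, and fix a compact neighborhood $M_0$ of $0$ in $M$. For each $\xi$ in a small closed interval about $0$, there is a holomorphic function $Z(\xi,\cdot)$ on some $\Delta_{1/j}$, with graph in $M_0$ and $\Rea Z(\xi,0)=\xi$. For fixed $j$, the set of $\xi$ admitting such a function is compact by Montel's theorem. For some $j$, this set $G$ has positive measure.

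For $\xi>\xi'$ in $G$, the function $f=Z(\xi,\cdot)-Z(\xi',\cdot)$ satisfies
\[
|\Ima f|\le L|\Rea f|,\qquad \Rea f(0)=\xi-\xi'>0 .
\]
By the open mapping theorem $f$ has no zeros, so $\Rea f>0$. Harnack's inequality gives $|f|\le3(1+L)(\xi-\xi')$ on $\Delta_{1/(2j)}$. This is condition (i) of Proposition \ref{key}, with $N=1$. Condition (ii) holds because $\Rea Z(\xi,0)=\xi$. Condition (iii) holds with $\nu=i$. This contradiction proves (c). \qed

\begin{remark}
In (c), ``Lipschitz hypersurface'' cannot be replaced by ``topological hypersurface''. For $m\ge1$, the normalized Bers fiber space \cite{Be73} is a bounded realization of $\T_{g,m}$ as a family of quasidiscs over $\T_{g,m-1}$. Their boundaries move holomorphically, so they sweep out a topological hypersurface foliated by complex hypersurfaces. We do not decide whether $C^2$ can be replaced by $C^1$ or by Lipschitz in (b).
\end{remark}

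\begin{thebibliography}{LPW}

\bibitem[Be1]{Be70} L. Bers, \emph{On boundaries of Teichm\"uller spaces and on Kleinian groups I}, Ann. of Math. 91 (1970), 570--600.

\bibitem[Be2]{Be73} L. Bers, \emph{Fiber spaces over Teichm\"uller spaces}, Acta Math. 130 (1973), 89--126.

\bibitem[Be3]{Be81} L. Bers, \emph{The action of the modular group on the complex boundary}, in Riemann Surfaces and Related Topics, Ann. of Math. Stud. 97, 1981, 33--52.

\bibitem[Bi]{Bi} E. Bishop, \emph{Differentiable manifolds in complex Euclidean space}, Duke Math. J. 32 (1965), 1--21.

\bibitem[Fra]{Fra} S. Frankel, \emph{Complex geometry of convex domains that cover varieties}, Acta Math. 163 (1989), 109--149.

\bibitem[Fre]{Fre} M. Freeman, \emph{Local complex foliation of real submanifolds}, Math. Ann. 209 (1974), 1--30.

\bibitem[GL]{GL} F. Gardiner and N. Lakic, \emph{Quasiconformal Teichm\"uller Theory}, Amer. Math. Soc., 2000.

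\bibitem[GM]{GM} D. Gekhtman and V. Markovic, \emph{Classifying complex geodesics for the Carath\'eodory metric on low-dimensional Teichm\"uller spaces}, J. Anal. Math. 140 (2020), 669--694.

\bibitem[GS]{GS} S. Gupta and H. Seshadri, \emph{On domains biholomorphic to Teichm\"uller spaces}, Int. Math. Res. Not. (2020); arXiv:1701.06860.

\bibitem[Ki]{Kim} K.-T. Kim, \emph{On the automorphism groups of convex domains in $\C^n$}, Adv. Geom. 4 (2004), 33--40.

\bibitem[Kn]{Kn} F. Knudsen, \emph{The projectivity of the moduli space of stable curves III}, Math. Scand. 52 (1983), 200--212.

\bibitem[Le]{Le} L. Lempert, \emph{Holomorphic retracts and intrinsic metrics in convex domains}, Anal. Math. 8 (1982), 257--261.

\bibitem[LM]{LM} Y. Lin and V. Markovic, \emph{Carath\'eodory's metric on Teichm\"uller spaces}, arXiv:2603.21037.

\bibitem[LPW]{LPW} J. Liu, X. Pu and L. Wang, \emph{Local convexity obstructions for bounded realizations of Teichm\"uller space}, arXiv:2611.04653.

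\bibitem[LW]{LW} J. Liu and H. Wang, \emph{Localization of the Kobayashi metric and applications}, arXiv:2004.07421.

\bibitem[Mar]{Mar} V. Markovic, \emph{Carath\'eodory's metrics on Teichm\"uller spaces and L-shaped pillowcases}, Duke Math. J. 167 (2018), 497--535.

\bibitem[Mas]{Mas} B. Maskit, \emph{On boundaries of Teichm\"uller spaces and on Kleinian groups II}, Ann. of Math. 91 (1970), 607--639.

\bibitem[PW1]{PW1} X. Pu and L. Wang, \emph{Geometry of bounded domains with piecewise smooth boundary}, arXiv:2604.27337.

\bibitem[PW2]{PW2} X. Pu and L. Wang, \emph{Finite volume quotients of bounded domains with piecewise smooth boundary}, arXiv:2610.19807.

\bibitem[Su]{Su} D. Sullivan, \emph{On the ergodic theory at infinity of an arbitrary discrete group of hyperbolic motions}, in Riemann Surfaces and Related Topics, Ann. of Math. Stud. 97, 1981, 465--496.

\bibitem[Ta]{Tan} H. Tanigawa, \emph{Holomorphic mappings into Teichm\"uller spaces}, Proc. Amer. Math. Soc. 117 (1993), 71--78.

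\end{thebibliography}
\end{document}
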